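\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corA}{Corollary}
\theoremstyle{definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\dv}{div}
\def\lra{\longrightarrow}
\def\Z{{\mathbb Z}}
\def\P{{\mathbb P}}
\def\cO{{\mathcal O}}
\def\cP{{\mathcal P}}
\def\cA{{\mathcal A}}
\def\cE{{\mathcal E}}
\def\cG{{\mathcal G}}
\def\cK{{\mathcal K}}
\def\cQ{{\mathcal Q}}
\def\cS{{\mathcal S}}
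\def\cV{{\mathcal V}}
\def\cW{{\mathcal W}}

\title{The classification of Prym-Tyurin varieties of exponent 3\\
given by correspondences without fixed points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine all Prym-Tyurin varieties of exponent 3 defined by a correspondence
without fixed points. They are exactly the Jacobians and the products of two
Jacobians of trigonal curves, and the products arise only from the fibre products
found by Lange, Recillas and Rojas. We also characterize these fibre products by
their genus, without using a correspondence.
\end{abstract}

\section{Introduction}

Let $X$ be a smooth complex projective curve of genus $g$. An abelian subvariety
$P\subset JX$ is called a {\it Prym-Tyurin variety of exponent $e$} if the
canonical polarization of $JX$ induces on it $e$ times a principal polarization.
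The usual way to produce one goes back to Tyurin. Take an effective symmetric
correspondence $D\subset X\times X$ without fixed points whose endomorphism
$\gamma_D$ of $JX$ satisfies $(\gamma_D-1)(\gamma_D+e-1)=0$. By Kanev's theorem
(\cite{kan}, or \cite{lb}, Theorem 12.9.1), $P=\im(1-\gamma_D)$ is then a
Prym-Tyurin variety of exponent $e$. We shall call $D$ a {\it Tyurin
correspondence} if $e=3$ and $P\neq0$.

Exponent 1 gives the Jacobians, and exponent 2 was classified by Welters
\cite{wel}. Mumford \cite{mum} showed that a classical Prym variety decomposes
only when the base curve is hyperelliptic. For exponent 3, Lange, Recillas and
Rojas \cite{lrr} constructed a family of Tyurin correspondences from \'etale
triple coverings of hyperelliptic curves. Their main result (\cite{lrr},
Theorem 5.2) is that in this family $P\simeq JX_1\times JX_2$, where $X_1,X_2$ are
trigonal curves with fibre product $X$ over $\P^1$. Salomon \cite{sal} extended the
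construction to all exponents, and Carocca, Lange, Rodr\'{\i}guez and Rojas
\cite{clrr} to any number of factors. All these results start from a covering
$X\lra\P^1$ with prescribed monodromy. In the opposite direction, a very general
principally polarized abelian variety of dimension $\geq4$ is not Prym-Tyurin of
odd exponent, by the work of Engel, de Gaay Fortman and Schreieder \cite{egs}.

In this paper we identify $P$ for {\it every} Tyurin correspondence. No covering
of $\P^1$ is given and nothing is assumed to be general. By the degree $d$ of $D$
we mean the degree of the divisors $D(x)$.

\begin{thmA}
Let $D$ be a Tyurin correspondence of degree $d$ on $X$ and $u:X\lra P$ the
Abel-Prym map. Then one of the following holds, all isomorphisms being
isomorphisms of principally polarized abelian varieties.
\begin{enumerate}
\item[(a)] $P\simeq JY$, and $u$ is a triple covering $X\lra Y$ followed by an
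Abel map.
\item[(b)] $d=3$ and $P\simeq JY$. There is a covering $Y\lra\P^1$ of degree 5
such that $X$ is the normalization of the curve of unordered pairs in its fibres,
and $D$ sends a pair to the three pairs of the same fibre disjoint from it.
\item[(c)] $d=4$, $P\simeq JY$ with $g(Y)=2$, and $u$ embeds $X$ as a curve of
genus 10.
\item[(d)] $d=4$ and $P\simeq JX_1\times JX_2$ with $g(X_i)\geq1$. There are
triple coverings $X_i\lra\P^1$ with disjoint branch loci such that
$X=X_1\times_{\P^1}X_2$, and $D$ sends a point to the four points of the same fibre
which differ from it in both coordinates.
\end{enumerate}
\end{thmA}

In section 2 we recall the examples. Combined with Theorem A they give:

\begin{corA}
A principally polarized abelian variety is the Prym-Tyurin variety of a Tyurin
correspondence if and only if it is the Jacobian of a curve of positive genus, or
the product of the Jacobians of two such curves, each admitting a morphism of
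degree 3 to $\P^1$.
\end{corA}

The curves of \cite{lrr} have genus $3\dim P+4$. In sections 3 and 4 we show that
this number alone is responsible for the decomposition.

\begin{thmB}
Let $P\subset JX$ be any Prym-Tyurin variety of exponent 3 and dimension $n\geq3$,
and suppose $g\geq3n+4$. Then either the Abel-Prym map is as in (a), or $g=3n+4$,
$P\simeq JX_1\times JX_2$ and $X$ is the fibre product of two triple coverings
$X_i\lra\P^1$ with disjoint branch loci.
\end{thmB}

The curves in (b) have genus $3n+3$, so the hypothesis is sharp in every dimension.
Theorem B comes from a genus bound for curves of three times the minimal class.
For such curves Debarre proved $g\leq12n$ (\cite{deb}, Proposition 5.3), and for
$c$ times the minimal class on a generic abelian variety he conjectured
$g\leq cn+(c-1)^2$. Threefolds of Picard number one were studied by Macr\`{\i} and
Schmidt \cite{ms}. What we need, and prove in Theorem \ref{thm:genus}, is the case
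$c=3$ on {\it every} principally polarized abelian variety, together with the case
of equality. The main tools are Schreieder's theorem on curve summands of theta
divisors \cite{sch} and Bogomolov's inequality. The use of totally positive
algebraic integers in this context is taken from \cite{deb}.

Finally, in sections 5 and 6 we study a vector bundle of rank 3 on the theta divisor
of $P$ and complete the proof of Theorem A.

\section{Construction of the examples}

Let $(A,\Theta)$ be a principally polarized abelian variety of dimension $n\geq1$,
with $\Theta$ a symmetric divisor and $\theta$ its equation. For a morphism
$u:X\lra A$ let $u_*:JX\lra A$ be the induced homomorphism and $u^t:A\lra JX$ its
dual. We say that $u$ is {\it of class 3} if
$$
u_*[X]=3\,\frac{[\Theta]^{n-1}}{(n-1)!},\qquad\mbox{or equivalently}\qquad u_*u^t=3
$$
(see \cite{deb}, section 3). The differences of points of $u(X)$ then generate $A$.
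The Abel-Prym map of a Prym-Tyurin variety $P$ of exponent 3 is of class 3, and
$u^t$ is the inclusion of $P$ in $JX$ (\cite{lb}, section 12.2). For a Tyurin
correspondence we have $u^tu_*=1-\gamma_D$. We call $u$ {\it birational} if it is
birational onto its image.

\begin{lem}\label{lem:triple}
If $u$ is of class 3 and not birational, then $(A,\Theta)$ is a Jacobian $JY$ and
$u$ is a triple covering $X\lra Y$ followed by an Abel map. This is always the case
for $n=1$.
\end{lem}

\begin{proof}
The minimal class is indivisible, so $u$ has degree 1 or 3 onto its image, and
degree 3 if $n=1$. In the second case the image has minimal class and Matsusaka's
criterion (\cite{lb}, 11.8.1) applies.
\end{proof}

Recall from \cite{lb}, section 11.5, that a divisor on a product of two curves
induces the zero homomorphism if and only if its line bundle is an exterior tensor
product, and that symmetric correspondences $T,T'$ of degrees $d,d'$ satisfy
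\begin{equation}\label{eq:trace}
T\cdot T'=2dd'-\Tr_r(\gamma_T\gamma_{T'}),
\end{equation}
where $\Tr_r$ is the rational trace. Let $\Delta$ be the diagonal of $X\times X$.

\begin{lem}\label{lem:degree}
Let $D$ be a Tyurin correspondence of degree $d$ and $n=\dim P$. Then $g=3n+d$, and
$D$ is not a linear combination of the graphs of two involutions. In particular
$d\geq2$, and $D$ is reduced if $d=3$.
\end{lem}

\begin{proof}
On $T_0JX$ the endomorphism $\gamma=\gamma_D$ has the eigenvalues $-2$ and $1$ with
multiplicities $n$ and $g-n$. So $0=D\cdot\Delta=2d-2(g-3n)$, and both eigenvalues
occur. Suppose $\gamma=k\iota_1+l\iota_2$ with involutions $\iota_1,\iota_2$ and
integers $k,l$. Then $\gamma^2=k^2+l^2+kl(\iota_1\iota_2+\iota_2\iota_1)$ commutes
with $\iota_1$, and so does $\gamma=2-\gamma^2$. Hence $k\iota_1$ and $l\iota_2$
commute. The eigenvalues of $\gamma$ are then of the form $\pm k\pm l$ and all have
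the same parity, a contradiction.

Since $D$ misses $\Delta$, it contains no fibre of a projection. If $d\leq1$, or if
$d=3$ and $D$ is not reduced, then $D$ has at most two components, each symmetric
and of bidegree $(1,1)$. We have just excluded this.
\end{proof}

The following two constructions are known (see \cite{lrr}, \cite{sal} and
\cite{kan2}). We include the short verifications.

\begin{prop}\label{prop:product}
Let $f_i:X_i\lra\P^1$, $i=1,2$, be coverings with disjoint branch loci, with
$g(X_1)\geq1$ and $\deg f_2=3$. Assume that $\deg f_1=3$ or $X_2\simeq\P^1$. Let
$X=X_1\times_{\P^1}X_2$ with projections $q_i$, and $T_i=X\times_{X_i}X$. Then
\begin{equation}\label{eq:D}
D=X\times_{\P^1}X-T_1-T_2+\Delta
\end{equation}
is a Tyurin correspondence with $P\simeq JX_1\times JX_2$.
\end{prop}

\begin{proof}
The curve $X$ is a smooth ample divisor of $X_1\times X_2$, hence connected. The
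divisor $D$ is the closure of the set of pairs $(x,y)$ in a common fibre over $\P^1$
with $q_1(x)\neq q_1(y)$ and $q_2(x)\neq q_2(y)$. It has no fixed point, because for
each $x$ one of the $f_i$ is injective near $q_i(x)$. By \eqref{eq:D},
$1-\gamma_D=q_1^*q_{1*}+q_2^*q_{2*}$. Now $q_{i*}q_i^*=3$ on $JX_i$, and
$q_{i*}q_j^*=0$ for $i\neq j$, since this map factors through $J\P^1$. Hence
$(1-\gamma_D)^2=3(1-\gamma_D)$, and $q_1^*+q_2^*:JX_1\times JX_2\lra P$ is an
isogeny. It pulls back three times the principal polarization of $P$ to three times
the product polarization, so it is an isomorphism.
\end{proof}

Any two branch loci can be made disjoint by an automorphism of $\P^1$. So
Proposition \ref{prop:product} proves the ``if'' part of the Corollary.

\begin{exa}\label{exa:five}
Let $Y\lra\P^1$ be simply ramified of degree 5, with $g(Y)=n\geq2$. The unordered
pairs in the fibres form a smooth irreducible curve $X\subset Y^{(2)}$, of genus
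$3n+3$ by the Hurwitz formula. Let $D$ be as in (b). It has no fixed point, since a
transposition never takes a pair to a disjoint one. For the natural map
$j:X\lra JY$, counting in a fibre gives $j_*j^t=3$ and $j^tj_*=1-\gamma_D$. As
above, $D$ is a Tyurin correspondence with $P\simeq JY$. Its Abel-Prym map is $j$,
which is birational.
\end{exa}

\section{The Picard sheaves}

In this section $u:X\lra A$ is birational of class 3, so that $n\geq2$.

We identify $NS(A)$ with the group of symmetric endomorphisms of $A$, the class of
$\Theta$ corresponding to $1$ (\cite{lb}, section 5.2). A class $\sigma$ acts on
$T_0A$ as a self-adjoint operator whose characteristic polynomial lies in $\Z[t]$.
It is ample, respectively nef, if and only if its eigenvalues are $>0$, respectively
$\geq0$. Moreover $\chi(\sigma)=\det\sigma$ and
$\sigma\cdot\Theta^{n-1}=(n-1)!\tr\sigma$. Comparing the arithmetic and the
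geometric mean we get
\begin{equation}\label{eq:mean}
\tr\sigma\geq n\quad\mbox{for ample $\sigma$, with equality only for }\sigma=1.
\end{equation}

We use the following theorem of Schreieder (\cite{sch}, Theorem 1). As usual
$W_k\subset JY$ is the image of $Y^{(k)}$.

\begin{thm}\label{thm:sch}
Let $\Xi$ be an irreducible divisor defining a principal polarization of $A$.
Suppose $\Xi=Y+Z$ with an irreducible curve $Y$ and an irreducible subvariety $Z$ of
codimension 2. Then $Y$ is smooth, and there is an isomorphism $(A,\Xi)\simeq JY$
under which $Y$ and $Z$ become translates of $W_1$ and $W_{n-2}$.
\end{thm}

\begin{lem}\label{lem:summand}
Let $\Xi$ be an irreducible divisor defining a principal polarization of $A$, and
$\rho$ an automorphism of the abelian variety $A$. Then the set
$\{a\in A\;|\;a+\rho u(X)\subset\Xi\}$ is empty or of codimension $\geq3$.
\end{lem}

\begin{proof}
Otherwise it contains an irreducible $Z$ of codimension 2. Since $Z$ is not
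invariant under all differences of points of $\rho u(X)$, we have $Z+\rho u(X)=\Xi$.
By Theorem \ref{thm:sch} the class of $\rho u(X)$ in $H_2(A,\Z)$ is indivisible.
But it is divisible by 3.
\end{proof}

Let $\cP$ be the Poincar\'e bundle on $A\times A$, normalized so that
$\theta(\,\cdot+b)$ is a section of $\cO(\Theta)\otimes\cP_b$. For a line bundle $F$
on $X$ define the {\it Picard sheaves}
$$
R^i_u(F)=R^ip_{A*}\big(p_X^*F\otimes(u\times1)^*\cP\big),\qquad i=0,1.
$$
They are the kernel and cokernel of a map of vector bundles $\cK^0\lra\cK^1$ whose
fibre at $a$ computes the cohomology of $F\otimes u^*\cP_a$. In particular
$R^0_u(F)$ is reflexive. By Grothendieck-Riemann-Roch and relative duality,
\begin{equation}\label{eq:grr}
\ch R^0_u(F)-\ch R^1_u(F)=\chi(F)-3\Theta,\qquad
R^1_u(F)^\vee\simeq R^0_{-u}(\omega_X\otimes F^{-1}).
\end{equation}
(The first formula is the pull-back by $u^t$ of the corresponding one on $JX$.)
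Note that $-u$ is also birational of class 3.

\begin{lem}\label{lem:sub}
Let $\cS\subset R^0_u(F)$ be a subsheaf of rank $r\geq1$. Then $\sigma=-c_1(\cS)$ is
ample. If $r\geq2$, it is not a principal polarization.
\end{lem}

\begin{proof}
Evaluation at $x\in X$ gives a map $\cS\lra\cP_{u(x)}$. Put
$\Lambda=(\det\cS)^{-1}$. Taking determinants we obtain sections
$$
\phi(x_1,\ldots,x_r)\in H^0(A,\Lambda\otimes\cP_{u(x_1)+\cdots+u(x_r)}).
$$
They are nonzero for general $x_i$, because the general fibre of $\cS$ is an
$r$-dimensional space of sections of a line bundle on $X$. An effective line bundle
of class $\sigma$ is trivial on $A'=(\ker\sigma)^0$. Varying $x_1$ we see that
$\cP_{u(x)-u(y)}$ is trivial on $A'$ for all $x,y$. Hence every $\cP_b$ is trivial on
$A'$. So $A'=0$ and $\sigma$ is ample.

Suppose $r\geq2$ and $\sigma$ is principal, that is, an automorphism of $A$. Put
$v=\sigma^{-1}u$. Fix general points $x_3,\ldots,x_r$ and drop them from the notation.
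There is a divisor $\Xi$ of class $\sigma$ such that $\phi(x,y)$ has divisor
$\Xi-v(x)-v(y)$ for general $x,y$. We use the Pl\"ucker relation
\begin{equation}\label{eq:pl}
\phi(x,y)\phi(z,z')-\phi(x,z)\phi(y,z')+\phi(x,z')\phi(y,z)=0
\end{equation}
for general $x,y,z,z'$.

If $\Xi$ is reducible, then $(A,\Xi)$ is a product $A_1\times A_2$, and the three
terms of \eqref{eq:pl} are nonzero decomposable tensors. The sum of the first two
being decomposable, they have proportional factors on $A_1$ or on $A_2$. Let $v_0$
be the component of $v$ in an indecomposable factor of that $A_i$. Comparing
divisors gives $v_0(y)=v_0(z)$ or $v_0(x)=v_0(z')$. This is false, since $v_0$ is
not constant.

If $\Xi$ is irreducible, fix $y,z$ and a component $Z$ of
$(\Xi-v(y))\cap(\Xi-v(z))$. It has codimension 2. The first two terms of
\eqref{eq:pl} vanish on $Z-v(x)$, hence so does the third. So for general $(x,z')$
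$$
Z+v(z')\subset\Xi\qquad\mbox{or}\qquad Z+v(y)+v(z)-v(x)\subset\Xi.
$$
Both conditions are closed, so one of them holds for all $(x,z')$. This contradicts
Lemma \ref{lem:summand} with $\rho=\pm\sigma^{-1}$.
\end{proof}

\section{The genus of the curve $X$}

Stability means slope stability with respect to $\Theta$. For a torsion free sheaf
put $\disc=c_1^2-2\rk\cdot\ch_2$. We need three known results.
\begin{enumerate}
\item[(S1)] A stable reflexive sheaf $\cE$ on $A$ satisfies
$\disc(\cE)\cdot\Theta^{n-2}\geq0$. If equality holds, $\cE$ is locally free and
projectively flat (\cite{bs}, Corollary 3).
\item[(S2)] A semistable sheaf remains semistable on a general complete
intersection curve of large degree (\cite{hl}, Theorem 7.2.1).
\item[(S3)] If a vector bundle $\cE$ on a product of smooth curves $B\times B'$ is
semistable on the general curve $B\times\{b'\}$, then $\disc(\cE)\geq0$.
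\end{enumerate}
The last one is a form of Bogomolov's theorem (\cite{hl}, Theorem 7.3.3): if
$\disc(\cE)<0$, there is a subsheaf $\cE'$ such that
$c_1(\cE')/\rk\cE'-c_1(\cE)/\rk\cE$ lies in the open positive cone, and such a class
has positive degree on $B\times\{b'\}$.

\begin{prop}\label{prop:irred}
Let $u:X\lra A$ be birational of class 3. If $\Theta$ is irreducible and $n\geq3$,
then $g\leq3n+3$.
\end{prop}

\begin{proof}
Suppose $g\geq3n+4$. Choose an effective divisor $\mathfrak d$ of degree $g-3n-4$ on
$X$ and put $F=u^*\cO(\Theta)\otimes\cO_X(\mathfrak d)$. Then $\chi(F)=-3$. Write
$\cA=R^0_u(F)$ and $\cG=R^1_u(F)$, so that
\begin{equation}\label{eq:ch}
\ch\cG=\ch\cA+3+3\Theta.
\end{equation}
The section $\theta(u(x)+a)$ defines a nonzero map $\cO(-\Theta)\lra\cA$. Hence
$\rk\cA\geq1$ and $\rk\cG\geq4$.

\medskip\noindent
{\it Step 1: the invariants of $\cG$.} By \eqref{eq:grr} and Lemma \ref{lem:sub} the
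classes $\alpha=-c_1(\cA)$ and $\beta=-c_1(\cG^\vee)$ are ample, and $\beta$ is not
principal. If $\tau$ is the effective divisor associated to the torsion of $\cG$,
then \eqref{eq:ch} gives
$$
\alpha+\beta+\tau=3.
$$
So the eigenvalues of $\beta-2$ lie in the open interval $(-2,1)$. By Kronecker's
theorem, an algebraic integer with all its conjugates in $[-2,2]$ is conjugate to
some $2\cos(2\pi/N)$. Here only $N=3,4,5$ are possible. Thus the eigenvalues of
$\beta$ are roots of $(t-2)h(t)$, where
$$
h(t)=(t-1)(t^2-3t+1).
$$
Since $h(2)=-1$, the endomorphism $-h(\beta)$ is a symmetric idempotent in
$\End A$. As $(A,\Theta)$ is indecomposable, it is $0$ or $1$. If $h(\beta)=0$, then
$\beta$ is a unit, that is, principal. Therefore $\beta=2$.

Now $\alpha+\tau=1$, and \eqref{eq:mean} gives $\alpha=1$ and $\tau=0$. By Lemma
\ref{lem:sub} the reflexive sheaf $\cA$ has rank 1, so $\cA=\cO(-\Theta)$. The map
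$\cA\lra\cK^0$ vanishes exactly on $V=\{a\;|\;a+u(X)\subset\Theta\}$, which has
codimension $\geq3$ by Lemma \ref{lem:summand}. Outside $V$ the sheaf $\cG$ has the
locally free resolution $\cK^0/\cA\lra\cK^1$, so it has no associated point of
codimension $\geq2$ there. As $\tau=0$, the torsion of $\cG$ is supported on $V$.
Hence $\cE=\cG^{\vee\vee}$ satisfies
$$
\rk\cE=4,\qquad c_1(\cE)=2\Theta,\qquad\ch_2(\cE)=\tfrac12\Theta^2+[Z_1],
$$
where $Z_1$ is an effective cycle of codimension 2, possibly zero.

\medskip\noindent
{\it Step 2: $\cE$ is not stable.} We have $\disc(\cE)=-8[Z_1]$. If $\cE$ were
stable, it would be a projectively flat vector bundle by (S1). Then
$\ch\cE=4\exp(\Theta/2)$ and
$$
\ch_3(\cE)=\frac12\cdot\frac{\Theta^3}{3!}.
$$
But the Chern character of a vector bundle on a torus is an integral class (a
consequence of Bott periodicity), while $\Theta^3/3!$ is nonzero and indivisible for
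$n\geq3$.

\medskip\noindent
{\it Step 3: the destabilizing quotient.} By Step 2, $\cE$ has a torsion free
quotient $\cQ_0$ of rank $r\in\{1,2,3\}$ such that $\sigma=c_1(\cQ_0)$ satisfies
$\tr\sigma\leq rn/2$. The dual of any torsion free quotient of $\cE$ is a subsheaf of
$\cG^\vee$. So by Lemma \ref{lem:sub} and \eqref{eq:mean}, every such quotient of
rank 1 has $\tr c_1\geq n$, and every one of rank 2 has $\tr c_1>n$. It follows that
$r=3$, that $\cQ_0$ is stable, and that $\sigma$ is ample and different from $1$.

The kernel of $\cE\lra\cQ_0$ is reflexive of rank 1, hence a line bundle of class
$2\Theta-\sigma$. So the stable reflexive sheaf $\cQ=\cQ_0^{\vee\vee}$ has
$\ch_2(\cQ)=\frac12\Theta^2-\frac12(2\Theta-\sigma)^2+[Z_2]$ with $Z_2$ effective.
This gives
\begin{equation}\label{eq:zeta}
\disc(\cQ)=\zeta^2-6[Z_2],\qquad\mbox{where }\zeta=3\Theta-2\sigma,\quad\tr\zeta\geq0.
\end{equation}

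We claim that $\zeta$ is nef. If $\tr\zeta=0$, then $\zeta^2\cdot\Theta^{n-2}\geq0$
by (S1), and the Hodge index theorem gives $\zeta=0$. So assume $\tr\zeta>0$. By (S2)
there is a smooth curve $B\subset A$, of class proportional to $\Theta^{n-1}$, along
which $\cQ$ is locally free and semistable. The same then holds for the general
translate of $B$, and $\zeta\cdot B>0$. Let $\nu:B'\lra A$ be the normalization of an
arbitrary irreducible curve in $A$, and consider for general $t\in A$ the map
$$
m:B\times B'\lra A,\qquad(b,b')\mapsto b+\nu(b')+t.
$$
Its image misses the locus where $\cQ$ is not locally free, since that has
codimension $\geq3$. Also $m^*[Z_2]\geq0$, since $t$ is general. By (S3),
\eqref{eq:zeta} and the Hodge index theorem on $B\times B'$,
$$
0\leq\disc(m^*\cQ)\leq(m^*\zeta)^2\leq2\,(\zeta\cdot B)\deg\nu^*\zeta.
$$
Hence $\deg\nu^*\zeta\geq0$, which proves the claim.

So the eigenvalues of $\sigma$ lie in $(0,\frac32]$. The eigenvalues of $\sigma-1$ are
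then the roots of a monic integral polynomial and have absolute value $<1$, so they
vanish. Thus $\sigma=1$, a contradiction.
\end{proof}

\begin{prop}\label{prop:red}
Let $u:X\lra A$ be of class 3 with $\Theta$ reducible and $g\geq3n+2$. Then
$A=JX_1\times JX_2$, and $u$ is given by triple coverings $q_i:X\lra X_i$ followed by
Abel maps. The map $(q_1,q_2)$ is birational onto a curve $X'\subset X_1\times X_2$
of arithmetic genus $3n+4$, and $X'\in|M_1\boxtimes M_2|$ with $\deg M_i=3$.
\end{prop}

\begin{proof}
Write $A=A_1\times\cdots\times A_k$ with $k\geq2$ and $A_i$ indecomposable of
dimension $n_i\geq1$. The components $u_i$ of $u$ are of class 3, and
$u_{i*}u_j^t=0$ for $i\neq j$. As $g\geq3n_i+5$, the map $u_i$ is not birational. For
$n_i\geq3$ this is Proposition \ref{prop:irred}. For $n_i=2$ it holds because a curve
of class $3\Theta$ on a surface has arithmetic genus 10. By Lemma \ref{lem:triple},
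$A_i=JX_i$ and $u_i$ comes from a triple covering $q_i:X\lra X_i$.

If $(q_1,q_2)$ were not birational, its image $X'$ would be the graph of an
isomorphism, contradicting $q_{2*}q_1^*=0$. So $X'$ has bidegree $(3,3)$ and induces
the zero homomorphism. Hence $X'\in|M_1\boxtimes M_2|$ with $\deg M_i=3$, and by
adjunction $p_a(X')=3(n_1+n_2)+4$. Finally $3n+2\leq g\leq p_a(X')$ forces $k=2$.
\end{proof}

\begin{thm}\label{thm:genus}
Let $(A,\Theta)$ be any principally polarized abelian variety of dimension $n$ and
$u:X\lra A$ birational of class 3. Then $g\leq3n+4$. If equality holds, $u$ is an
embedding, and either $n=2$, or $A=JX_1\times JX_2$ and $X$ is the fibre product of
two triple coverings $X_i\lra\P^1$ with disjoint branch loci.
\end{thm}

\begin{proof}
For $n=2$ this is the adjunction formula. Let $n\geq3$ and $g\geq3n+4$. By Proposition
\ref{prop:irred}, $\Theta$ is reducible. By Proposition \ref{prop:red}, $g=3n+4$ and
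$X\simeq X'$. We may assume $g(X_1)\geq2$, so that $h^0(M_1)\leq2$. Hence $X'$ has an
equation $s_0\otimes t_1-s_1\otimes t_0$ with $s_j\in H^0(M_1)$ and
$t_j\in H^0(M_2)$. Since $X'$ contains no fibre, neither pair of sections has a
common zero. So $X'$ is the fibre product of the triple coverings $(s_0:s_1)$ and
$(t_0:t_1)$. A common branch point would give a singular point of $X'$.
\end{proof}

Theorem B follows by applying Lemma \ref{lem:triple} and Theorem \ref{thm:genus} to the
Abel-Prym map.

\section{The theta divisor of $P$}

From now on $D$ is a Tyurin correspondence of degree $d$ with equation $\kappa$, and
$u:X\lra A=P$ is its Abel-Prym map. Put $\delta(x,y)=u(x)-u(y)$. The line bundle
$\delta^*\cO(\Theta)$ on $X\times X$ is symmetric of degree $3n$ and induces the
endomorphism $u^tu_*=1-\gamma_D$. Hence
$$
\delta^*\cO(\Theta)\otimes\cO(D-\Delta)\simeq\eta\boxtimes\eta
$$
for some line bundle $\eta$ on $X$. Restricting to $\Delta$, which $D$ does not meet,
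we get $\eta^2\simeq\omega_X$. Write $\eta_a=\eta\otimes u^*\cP_a$. By the theorem of
the cube,
\begin{equation}\label{eq:S}
S_a(x,y)=\kappa(x,y)\,\theta\big(a+u(x)-u(y)\big)
\end{equation}
is a section of $(\eta_a\boxtimes\eta_{-a})(\Delta)$ which depends holomorphically on
$a\in P$, with values in $\cO(\Theta)$. After rescaling $\kappa$, its residue along
$\Delta$ is $\theta(a)$. In other words $S_a/\theta(a)$ is the Szeg\H{o} kernel of
$\eta_a$. For $a\in\Theta$ there is no pole, so that
$S_a\in H^0(\eta_a)\otimes H^0(\eta_{-a})$. The next lemma is a version of Kanev's
description of $\Theta$ in \cite{kan}.

\begin{lem}\label{lem:rank}
If $a$ is a smooth point of $\Theta$, then $h^0(\eta_a)=h^0(\eta_{-a})=3$ and the
tensor $S_a$ has rank 3. For every $a\in\Theta$ its rank is at most 3.
\end{lem}

\begin{proof}
Let $\mathfrak d=y_1+\cdots+y_m$ be a reduced divisor with $m\geq g$. The polar part
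maps
$$
\Phi(a):H^0(\eta_a(\mathfrak d))\lra\eta_a(\mathfrak d)|_{\mathfrak d}
$$
form a homomorphism of vector bundles of rank $m$ on $P$, and
$\ker\Phi(a)=H^0(\eta_a)$. The section $S_a(\,\cdot\,,y_j)$ has residue $\theta(a)$ at
$y_j$ and no other pole. So these sections define, locally on $P$, a map $\Psi$ in
the opposite direction with $\Phi\Psi=\theta\cdot\mathrm{id}$. Hence the divisor of
$\det\Phi$ is supported on $\Theta$. Its class is $3\Theta$ by \eqref{eq:grr}. Since
$\Theta$ is reduced with numerically independent components, this divisor equals
$3\Theta$.

Take a small disc transversal to $\Theta$ at the smooth point $a$, with coordinate
$t=\theta$. In suitable bases $\Phi=\mathrm{diag}(t^{k_i})$ on this disc, with
$k_i\geq0$ and $\sum k_i=3$. Then $\Psi=\mathrm{diag}(t^{1-k_i})$. So three of the
$k_i$ equal 1 and the others vanish. Therefore $h^0(\eta_a)=3$ and $\Psi(a)$ has rank
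3, which means that the $S_a(\,\cdot\,,y_j)$ span $H^0(\eta_a)$. By Riemann-Roch also
$h^0(\eta_{-a})=3$. Finally the $4\times4$ determinants $\det S_a(x_i,x_j')$ vanish on
the smooth locus of $\Theta$, hence on all of $\Theta$.
\end{proof}

\begin{prop}\label{prop:cased}
If $\Theta$ is reducible, then $(X,D)$ is as in case (d) of Theorem A.
\end{prop}

\begin{proof}
By Lemma \ref{lem:degree} we may apply Proposition \ref{prop:red}. We keep its
notation and obtain $2\leq d\leq4$. Put $T_i=X\times_{X_i}X$. Choose $a=(a_1,a_2)$
with $a_i$ a smooth point of the theta divisor $\{\theta_i=0\}$ of $JX_i$. By
Riemann's theorem, the divisor of $\theta_i(a_i+p-p')$ on $X_i\times X_i$ is the sum
of the diagonal and of fibres of the projections. So by \eqref{eq:S} the divisor of
$S_a$, as a section of $\eta_a\boxtimes\eta_{-a}$, is the sum of fibres and of
$$
T=D+T_1+T_2-\Delta.
$$
Removing fibres does not change the rank of a tensor, and $T$ is symmetric. By Lemma
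\ref{lem:rank}, $T$ is therefore the divisor of a symmetric or skew tensor of rank
$\leq3$ in $H^0(M)\otimes H^0(M)$, for some line bundle $M$. It contains $\Delta$
exactly once, whereas a symmetric tensor vanishes to even order along $\Delta$. So the
tensor is skew, hence of rank 2, say $s_0\wedge s_1$.

As $T$ contains no fibre, $s_0$ and $s_1$ have no common zero. They define a covering
$\pi:X\lra\P^1$ of degree $d+5$ with $T=X\times_{\P^1}X$. Since $T_i\subset T$, we have
$\pi=f_i\circ q_i$ with coverings $f_i:X_i\lra\P^1$. So 3 divides $d+5$, which gives
$d=4$ and $\deg f_i=3$. Now $g=p_a(X')$, so $X\simeq X'$. The curve $X'$ is contained in
$X_1\times_{\P^1}X_2$ and has the same bidegree, so the two coincide. The branch loci
are disjoint because $X'$ is smooth, and $D$ is given by \eqref{eq:D}.
\end{proof}

\section{The correspondences of degree at most 3}

In this section we assume that $u$ is birational, $\Theta$ is irreducible and $d\leq3$.
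In particular $n\geq2$. Define $w:X\times X\lra P$ by $w(x,y)=u(x)+u(y)$. The line
bundle $w^*\cO(\Theta)$ is symmetric of degree $3n$ and induces $\gamma_D-1$. So
\eqref{eq:trace} gives
\begin{equation}\label{eq:w}
D\cdot w^*\Theta=6nd-12n.
\end{equation}
If $d=2$, then $w$ has a constant value $c$ on each component of $D$. Since $u$ is
birational, such a component is the graph of the involution of $X$ induced by
$z\mapsto c-z$. This contradicts Lemma \ref{lem:degree}. Hence $d=3$, and $D$ is
reduced by the same lemma.

From $u_*\gamma_D=-2u_*$ we get a constant $c_0\in P$ such that
\begin{equation}\label{eq:sum}
u(y)+u(y')+u(y'')=c_0-2u(x)\qquad\mbox{whenever }D(x)=y+y'+y''.
\end{equation}

\begin{prop}\label{prop:jac}
There is a curve $Y$ and an isomorphism $P\simeq JY$ under which $w(D)$ is a translate
of $-W_1$.
\end{prop}

\begin{proof}
By the theorem of Ein and Lazarsfeld \cite{el}, $\Theta$ is normal. Let $U$ be its
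smooth locus. According to Lemma \ref{lem:rank} the spaces $H^0(\eta_a)^*$ and
$H^0(\eta_{-a})^*$ form vector bundles $\cV$ and $\cW$ of rank 3 on $U$, and $S$ defines
a perfect pairing $\cV\otimes\cW\lra\cO_U(\Theta)$. In particular
\begin{equation}\label{eq:det}
\det\cV\otimes\det\cW\simeq\cO_U(3\Theta),\qquad
\textstyle\bigwedge^2\cV\simeq\det\cV\otimes\cW(-\Theta).
\end{equation}
Evaluation at $x\in X$ gives sections $s_x$ of $\cV\otimes\cP_{u(x)}$ and $t_x$ of
$\cW\otimes\cP_{-u(x)}$. For $x\neq y$, formula \eqref{eq:S} says that
$\langle s_x,t_y\rangle$ is zero if $(x,y)\in D$, and a nonzero multiple of
$\theta(a+u(x)-u(y))$ otherwise.

If $s_x$ or $t_x$ vanishes at $a$, then $a+u(x)-u(X)$ or $a-u(x)+u(X)$ lies in $\Theta$.
So by Lemma \ref{lem:summand} neither section vanishes along a divisor of $U$. It
follows that $s_y\wedge s_{y'}\neq0$ whenever $b=u(y')-u(y)\neq0$. Indeed, otherwise
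$s_{y'}/s_y$ would extend to a nonzero section of $\cP_b$ on $\Theta$, whereas
$H^0(P,\cP_b)=H^1(P,\cP_b(-\Theta))=0$. In the same way $t_y\wedge t_{y'}\neq0$.

Let $\epsilon=(x,y)$ be a general point of any component of $D$, and write
$D(x)=y+y'+y''$. Then $u(y')\neq u(y'')$, and by \eqref{eq:sum}
$$
u(x)+u(y')+u(y'')=c_0-w(\epsilon).
$$
Since $t_x$ is orthogonal to $s_{y'}$ and $s_{y''}$, it is proportional to their wedge
product under \eqref{eq:det}. The same holds with $s$ and $t$ interchanged. Thus
$s_{y'}\wedge s_{y''}=\phi_\epsilon t_x$ and $t_{y'}\wedge t_{y''}=\psi_\epsilon s_x$
with nonzero regular sections
$$
\phi_\epsilon\in H^0\big(U,(\det\cV)(-\Theta)\otimes\cP_{c_0-w(\epsilon)}\big),\qquad
\psi_\epsilon\in H^0\big(U,(\det\cW)(-\Theta)\otimes\cP_{w(\epsilon)-c_0}\big).
$$
Let $\epsilon'$ be a second such point and $b=w(\epsilon')-w(\epsilon)$. By
\eqref{eq:det} and normality, $\phi_\epsilon\psi_{\epsilon'}$ is a section of
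$\cO_\Theta(\Theta)\otimes\cP_b$. If $b\neq0$, the bundle $\cP_b$ has no cohomology on
$P$, so this section is a multiple of $\theta(\,\cdot+b)$. Hence
\begin{equation}\label{eq:split}
\dv\phi_\epsilon+\dv\psi_{\epsilon'}=\Theta\cap\big(\Theta+w(\epsilon)-w(\epsilon')\big)
\qquad\mbox{if }w(\epsilon)\neq w(\epsilon').
\end{equation}

By \eqref{eq:w}, $w(D)$ contains an irreducible curve $B$. Let $A'\neq0$ be the abelian
subvariety generated by $B-B$, and fix $\epsilon,\epsilon'$ with
$w(\epsilon)\neq w(\epsilon')$. Some component $Z$ of \eqref{eq:split} is not invariant
under $A'$. For otherwise the class $\Theta^2$ would be a pull-back from $P/A'$, and its
contraction $2\Theta\wedge\iota_v\Theta$ with a nonzero $v\in T_0A'$ would vanish. This
is impossible, as multiplication by $\Theta$ is injective on $H^1$ for $n\geq2$.

If $Z\subset\dv\phi_\epsilon$, we let $\epsilon'$ vary over all components of $D$ in
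\eqref{eq:split} and get $Z-w(\epsilon)+w(D)\subset\Theta$. If
$Z\subset\dv\psi_{\epsilon'}$, we let $\epsilon$ vary and get
$Z+w(\epsilon')-w(D)\subset\Theta$. So for a translate $Z'$ of $Z$ and one choice of
sign,
$$
Z'\pm w(D)\subset\Theta\qquad\mbox{and}\qquad Z'\pm B=\Theta.
$$
By Theorem \ref{thm:sch}, $P\simeq JY$, and $\pm B$ and $Z'$ are translates of $W_1$ and
$W_{n-2}$. A divisor class $c$ of degree 1 with $c+W_{n-2}\subset W_{n-1}$ satisfies
$h^0(K_Y-c)\geq n-1$, so it lies in $W_1$ by Riemann-Roch. Hence $w(D)=B$. Composing the
isomorphism with $-1$ if necessary, we obtain the assertion.
\end{proof}

\begin{prop}\label{prop:caseb}
$(X,D)$ is as in case (b) of Theorem A.
\end{prop}

\begin{proof}
By Proposition \ref{prop:jac} there is a morphism $q:D\lra Y$ with
$w(x,y)=\mathrm{const}-[q(x,y)]$. It is symmetric, and its total degree is 6 by
\eqref{eq:w}. For general $x$ put $Q(x)=\sum_{y\in D(x)}q(x,y)$, an effective divisor of
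degree 3 on $Y$. Summing $w(x,y)$ over $y\in D(x)$ and using \eqref{eq:sum} we find
$$
u(x)=\mathrm{const}-[Q(x)].
$$
Substituting this in $w(x,y)=u(x)+u(y)$ shows that the divisors $Q(x)+Q(y)-q(x,y)$, for
$(x,y)\in D$, lie in one linear system $|\Lambda|$ of degree 5. In particular
$Q(y)-q(x,y)$ is an effective divisor of degree 2 in $|\Lambda-Q(x)|$. The class of
$Q(x)$ moves and $Y$ has at most one $g^1_2$. So for general $x$ this system consists of
a single divisor $\xi(x)$. Putting $E(x)=\xi(x)+Q(x)$ we obtain morphisms
$\xi:X\lra Y^{(2)}$ and $E:X\lra|\Lambda|$ with $u(x)=[\xi(x)]+\mathrm{const}$ and
\begin{equation}\label{eq:E}
E(x)=\xi(x)+\xi(y)+q(x,y)=E(y)\qquad\mbox{for }(x,y)\in D.
\end{equation}

The map $\xi$ is birational, since $u$ is. So for general $x$ the $\xi(y)$ with
$y\in D(x)$ are three different subdivisors of degree 2 of the divisor $E(x)-\xi(x)$ of
degree 3. Hence the latter is reduced, and these are all its subdivisors of degree 2.
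The same applies to the points reached from $x$ by applying $D$ once or twice. Write
$E(x)=p_1+\cdots+p_5$. Two different pairs in $\{1,\ldots,5\}$ are either disjoint or
disjoint from a common third pair. So every $p_i+p_j$ equals $\xi(x')$ for one of these
points $x'$, with $E(x')=E(x)$, and any three of the $p_i$ are distinct.

Thus $\Gamma=E(X)$ is a curve whose general member is reduced, $X$ is the normalization
of the curve of unordered pairs in the members of $\Gamma$, and $D$ is the relation of
being disjoint. No point of $Y$ lies on all members of $\Gamma$, since the pairs
containing it would form a proper component of $X$.

So a general point $p\in Y$ lies on at least one member of $\Gamma$, and only on general
ones. By \eqref{eq:E} each of them gives six points of $q^{-1}(p)$, one for each way of
dividing the other four points into a first and a second pair. As $\deg q=6$, there is
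exactly one such member. Hence the members of $\Gamma$ are the fibres of a covering of
degree 5 from $Y$ to the normalization of $\Gamma$. They are linearly equivalent, so this
normalization is $\P^1$.
\end{proof}

\begin{proof}[Proof of Theorem A and the Corollary]
If $u$ is not birational, Lemma \ref{lem:triple} gives (a). If $\Theta$ is reducible,
Proposition \ref{prop:cased} gives (d). Suppose that $u$ is birational and $\Theta$ is
irreducible. For $d\leq3$ Proposition \ref{prop:caseb} gives (b). For $d\geq4$ we have
$g\geq3n+4$ by Lemma \ref{lem:degree}, and Theorem \ref{thm:genus} gives (c). The
Corollary follows from Theorem A and Proposition \ref{prop:product}.
\end{proof}

\begin{rem}
In cases (b) and (d) the theorem determines $P$, $X$ and $D$. In cases (a) and (c) it
determines $P$ and the Abel-Prym map, but we do not say which of these curves carry a
Tyurin correspondence. Nor do we classify the Prym-Tyurin varieties of exponent 3 with
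$g\leq3n+3$ that are not given by a correspondence without fixed points.
\end{rem}

\begin{thebibliography}{99}

\bibitem{bs} S. Bando, Y.-T. Siu, Stable sheaves and Einstein-Hermitian metrics, in:
Geometry and Analysis on Complex Manifolds, World Scientific, 1994, 39--50.

\bibitem{lb} Ch. Birkenhake, H. Lange, Complex Abelian Varieties, 2nd edition,
Grundlehren 302, Springer, 2004.

\bibitem{clrr} A. Carocca, H. Lange, R. E. Rodr\'{\i}guez, A. M. Rojas, Products of
Jacobians as Prym-Tyurin varieties, Geom. Dedicata 139 (2009); arXiv:0805.4785.

\bibitem{deb} O. Debarre, Degrees of curves in abelian varieties, Bull. Soc. Math.
France 122 (1994), 343--361; numbering as in arXiv:alg-geom/9210005.

\bibitem{el} L. Ein, R. Lazarsfeld, Singularities of theta divisors and the birational
geometry of irregular varieties, J. Amer. Math. Soc. 10 (1997), 243--258.

\bibitem{egs} P. Engel, O. de Gaay Fortman, S. Schreieder, Matroids and the integral
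Hodge conjecture for abelian varieties, arXiv:2507.15704.

\bibitem{hl} D. Huybrechts, M. Lehn, The Geometry of Moduli Spaces of Sheaves, 2nd
edition, Cambridge University Press, 2010.

\bibitem{kan} V. Kanev, Principal polarizations of Prym-Tjurin varieties, Compositio
Math. 64 (1987), 243--270.

\bibitem{kan2} V. Kanev, Spectral curves and Prym-Tjurin varieties I, in: Abelian
Varieties (Egloffstein, 1993), de Gruyter, 1995.

\bibitem{lrr} H. Lange, S. Recillas, A. M. Rojas, A family of Prym-Tyurin varieties of
exponent 3, J. Algebra 289 (2005); arXiv:math/0412103.

\bibitem{ms} E. Macr\`{\i}, B. Schmidt, Derived categories and the genus of space curves,
Algebr. Geom. 7 (2020); arXiv:1801.02709.

\bibitem{mum} D. Mumford, Prym varieties I, in: Contributions to Analysis, Academic
Press, 1974, 325--350.

\bibitem{sal} R. Salomon, Prym varieties associated to graphs, J. Algebra 313 (2007);
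arXiv:math/0508322.

\bibitem{sch} S. Schreieder, Theta divisors with curve summands and the Schottky
problem, Math. Ann. 365 (2016); arXiv:1409.3134.

\bibitem{wel} G. E. Welters, Curves of twice the minimal class on principally polarized
abelian varieties, Indag. Math. 49 (1987), 87--109.

\end{thebibliography}

\end{document}
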